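\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\gp}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}

\newtheorem{lem}{Lemma}[section]
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.}}
{\hspace*{\fill}{$\Box$}\par\medskip}

\begin{document}
\title{Linearity and minimal dimension for free by cyclic groups
with polynomially growing monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the free by cyclic group $F_n\rtimes_\alpha\Z$ is linear over
$\C$ whenever $\alpha$ is polynomially growing. The faithful representation
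can be chosen so that any finitely many given elements outside $F_n$ have
unipotent powers. We also show that no single dimension serves for all of these
groups, which answers a question of Button: for each $n\geq 3$ the rank $n$
version of Gersten's group needs at least $n+2$ dimensions.
\end{abstract}

\section{Introduction}

A free by cyclic group is a semidirect product $F_n\rtimes_\alpha\Z$, where
$F_n$ is free of finite rank. These groups are residually finite, and it is a
long standing problem whether they are linear (\cite{ds} Problem 5). The word
hyperbolic ones are, because they are virtually special by \cite{hw} and
\cite{ag}. At the other extreme lie the groups where $\alpha$ is polynomially
growing, meaning that for each $g\in F_n$ the cyclically reduced length of
$\alpha^k(g)$ is bounded by a polynomial in $k$. These are the basic
non hyperbolic examples, as every other free by cyclic group is hyperbolic
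relative to subgroups of this kind (\cite{dl}, \cite{gh}). They need not be
virtually special, the standard example being Gersten's group \cite{ger}, where
$\alpha$ sends a free basis $a,b,c$ to $a,ba,ca^2$.

Button showed in \cite{but} that Gersten's group is not linear in positive
characteristic and does not embed in $GL(4,\C)$. He ended by asking whether all
free by cyclic groups are linear over $\C$, and whether they all embed in
$GL(N,\C)$ for one value of $N$. Soroko then excluded dimension 5 for Gersten's
group (see \cite{but2} and \cite{wtub}), and Wise \cite{wtub} has recently found
a faithful representation of dimension 6. In fact Wise proves linearity of every
residually finite tubular group, a tubular group being a finite graph of groups
with vertex groups $\Z^2$ and edge groups $\Z$. Related constructions in
\cite{wgr} and \cite{wy} have completed the proof that compact 3-manifold groups
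are linear. However the free by cyclic groups which are tubular groups or graph
manifold groups all come from automorphisms of at most linear growth.

Our main result is Theorem \ref{main}: \emph{the group $F_n\rtimes_\alpha\Z$ is
linear over $\C$ for every $n$ and every polynomially growing $\alpha$}. We also
answer Button's second question. He suggested a family of groups
$F_n\rtimes\Z$, starting with Gersten's group at $n=3$, as likely
counterexamples. Theorem \ref{low} shows that \emph{the $n$th group of this
family has no faithful representation of dimension less than $n+2$}. The case
$n=3$ is Button's theorem, and Wise's construction shows that the bound is right
to within a factor of 2. We do not settle the first question in full, since our
argument does not cover exponentially growing automorphisms whose mapping torus
contains $\Z^2$.

Up to finite index, the groups in Theorem \ref{main} are built from $\Z$ by
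repeated amalgams and HNN extensions over cyclic subgroups. The usual way to
make a representation of such a splitting faithful is Shalen's \cite{sha}:
introduce a transcendental and examine leading coefficients. We use the version
with rank one shears, where edge groups are detected by matrix coefficients, as
in \cite{dt}, \cite{wtub} and (with a different deformation) \cite{wy}. The
obstacle to iterating it is that it gives transcendental eigenvalues to the
elements which are hyperbolic on the Bass--Serre tree. At the next stage one of
these may have to be conjugated to an element whose eigenvalues are roots of
unity. We therefore mark all future edge groups at the outset, and only use
representations in which marked elements have unipotent powers.

Section 2 sets up an inductive hypothesis for this, in four parts. In Section 3
we extend representations from a vertex group while controlling the marked
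hyperbolic elements, using generation in algebraic groups. Section 4 deals with
three parts of the hypothesis and Section 5 with faithfulness, where the point
is to make the shears along each marked axis multiply to zero. The main theorem
follows in Section 6. Section 7 proves the lower bound and can be read on its
own.

\section{Preliminaries}

As in \cite{but}, we write $m_p(G)$ for the least dimension of a faithful
representation of $G$ over a field of characteristic $p$, and $m(G)$ for the
minimum over all $p$. Otherwise all representations and affine actions are
complex and finite dimensional.

\subsection{Fibred groups and their splittings}

We call a group $G$ \emph{fibred} if it is residually torsion free nilpotent and
comes with a surjection $\chi:G\rightarrow\Z$ whose kernel $F$ is free of finite
rank, possibly 0 or 1. A subgroup $H\not\leq F$ with $H\cap F$ finitely
generated is again fibred once $\chi$ is rescaled. In a fibred group roots are
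unique and no non trivial element is conjugate to its inverse. Two elements are
\emph{commensurable} if some non zero powers of them agree. By uniqueness of
roots, the elements commensurable with a given $s\notin F$ commute, and together
with 1 they form a subgroup on which $\chi$ is injective, hence a cyclic group.

A \emph{splitting} of $G$ will mean a cocompact action, preserving an
orientation of the edges, on a tree $T$ in which each edge stabiliser $G_\ep$ is
generated by an element $c_\ep$ with $\chi(c_\ep)=1$. Then $F$ acts with trivial
edge stabilisers, so its vertex stabilisers are free factors. Thus the vertex
groups of $G$ are fibred, as are the groups carried by connected subgraphs of
$T/G$. By uniqueness of roots, an element has the same fixed set in $T$ as its
non zero powers.

\begin{lem} \label{hier}
If $\alpha$ is polynomially growing then $F_n\rtimes_\alpha\Z$ has a fibred
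subgroup of finite index which is obtained from copies of $\Z$ by finitely many
splittings, the vertex groups of each being groups already obtained.
\end{lem}
\begin{proof}
By Bestvina, Feighn and Handel (\cite{bfh1}, \cite{bfh2}), a positive power of
$\alpha$ acts unipotently on $H_1(F_n)$ and is represented in $Out(F_n)$ by a
homotopy equivalence $f$ of a finite graph of the following form. It fixes every
vertex, and the edges $E_1,E_2,\ldots$ satisfy $f(E_i)=v_iE_iu_i$ for closed
paths $u_i,v_i$ which use only earlier edges. This power acts unipotently on
every lower central factor of $F_n$, so the group of its mapping torus is
residually torsion free nilpotent. The mapping torus is built from one circle
for each vertex by attaching in turn an annulus for each $E_i$, and both
boundary curves of this annulus have $\chi=1$.
\end{proof}

A subset is \emph{separable} if it is closed in the profinite topology. The
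separability in the next lemma was shown for polynomially growing monodromy in
\cite{dhkt}, but the case we need has a short proof.

\begin{lem} \label{sep}
If $G$ is fibred and $c,c'\notin F$ then $\gp{c}\gp{c'}$ is separable. If $c,c'$
are not commensurable then their images generate $\Z^2$ in some torsion free
nilpotent quotient $\Lambda$ of $G$.
\end{lem}
\begin{proof}
Suppose $c,c'$ are not commensurable and take $z=c^pc'^q\in F$ with $pq\neq 0$.
Then $z$ survives in a torsion free nilpotent quotient. On dividing by the last
term of the upper central series which misses $z$, we keep the quotient torsion
free and make $z$ central. Let $\Lambda$ be the image of $G$ in the product of
this quotient with $\chi(G)$. There $c^p,c'^q$ generate $\Z^2$, and so do $c,c'$
as roots are unique.

An element $g\in G$ in the closure of $\gp{c}\gp{c'}$ equals $c^kc'^l$ in the
profinite completion, for some $k,l\in\widehat{\Z}$. All subgroups of $\Lambda$
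are separable, so our $\Z^2$ is closed and inherits its full profinite topology.
Hence $k,l\in\Z$. If instead $c,c'$ are commensurable then
$\gp{c}\gp{c'}=\gp{s}$, and $s^k\in G$ gives $k\chi(s)\in\Z$, so $k\in\Z$.
\end{proof}

Let $G'$ have finite index in $G$. We regard classes in $H^1(T/G';\C)$ as
homomorphisms $G'\rightarrow\C$, which vanish on elliptic elements. A hyperbolic
element of $G'$ \emph{traces a circuit} if a fundamental segment of its axis
runs exactly once round an embedded cycle of $T/G'$.

\begin{lem} \label{cov}
Let $g_1,\ldots,g_k$ be hyperbolic in a splitting $T$ of $G$. Every finite index
subgroup of $G$ contains a finite index subgroup $G'$, for which $T$ is still a
splitting, such that each $G$-conjugate of each $g_i$ has a positive power in
$G'$ tracing a circuit.
\end{lem}
\begin{proof}
The pairs of consecutive edges on the axes of these conjugates form finitely
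many orbits. Edge groups are separable, so the given subgroup contains a normal
subgroup $G_1$ of finite index in $G$ such that no such pair lies in a single
$G_1$-orbit of edges. If $n$ is the exponent of $G/G_1$, we replace $G_1$ by
$G_1\cap\chi^{-1}(n\Z)$. Its edge groups are now $\gp{c_\ep^n}$, so $T$ is a
splitting of $G_1$.

The least positive powers in $G_1$ of our conjugates give finitely many immersed
circles in the graph $T/G_1$. By M.\,Hall's theorem each lifts to an embedding
in some finite cover, so in a common regular cover all of their elevations are
embedded. Take $G'$ to be the preimage in $G_1$ of the corresponding subgroup of
$\pi_1(T/G_1)$. It has the same edge stabilisers as $G_1$.
\end{proof}

\subsection{The inductive hypothesis}

A \emph{marking} of a fibred group is a finite subset $S$ of $G\setminus F$, and
an element is \emph{marked} if it is commensurable with a conjugate of a member
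of $S$. In a subgroup we always mark those elements which are marked in $G$.
This comes from a marking of the subgroup if the index is finite. It also does
so for a vertex group in a splitting where all $c_\ep$ are marked: a marked
element of the vertex group either fixes an incident edge, or fixes only that
vertex, and in the second case its $G$-conjugates in the vertex group are
already conjugate to it there.

A representation is \emph{tame} if each marked element has a unipotent positive
power. The list of Jordan block sizes of this power is the \emph{type} of the
element, and the representation is \emph{balanced} if all marked elements have
the same type. Both properties are preserved by direct sums, tensor and
symmetric powers, duals and restriction. They are also preserved by induction
from a finite index subgroup, because the type of $s$ in the induced
representation is the union of the types of its conjugates by coset
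representatives. (Here and later we pass to a power of an element, without
comment, when it does not lie in a finite index subgroup.) Note that a
representation is a direct summand of the result of restricting it and then
inducing, or of inducing and then restricting.

A \emph{tame function} is a matrix coefficient $g\mapsto f(\rho(g)v)$ of a tame
representation $\rho$. Tame functions form an algebra which is closed under
translations and complex conjugation, and which contains the homomorphisms to
$\C$. A tame function on a finite index subgroup stays tame when extended by a
constant. If a tame function is invariant under a subgroup $A$ on the left and
$B$ on the right, then we can take $f$ to be fixed by $A$ and $v$ by $B$: use
the span of its right translates, with $f$ being evaluation at 1.

We say that a tame function $\beta\geq 0$ \emph{cuts out} $\gp{c}\gp{c'}$ if
this is its zero set and $\beta(cg)=\beta(g)=\beta(gc')$ for all $g$. It is
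enough to find finitely many tame functions with this invariance and this common
zero set, as we can add the squares of their moduli. It is also enough to cut
out $\gp{c^p}\gp{c'^q}$ for some $p,q>0$, as we can then replace $\beta$ by
\begin{equation} \label{av}
g\mapsto\prod_{a=0}^{p-1}\prod_{b=0}^{q-1}\beta(c^agc'^b).
\end{equation}

Finally, an affine action on a vector space is \emph{good} if the linear part of
each marked element $s$ has finite order. Some positive power $s^n$ is then
translation by $\chi(s^n)\delta(s)$, for a vector $\delta(s)$ which we call the
\emph{drift} of $s$.

A marked fibred group is \emph{flexible} if the following all hold.
\begin{itemize}
\item[(F1)] It has a faithful tame representation.
\item[(F2)] Every tame representation is a direct summand of a balanced one.
\item[(F3)] Any two marked elements which are not commensurable have different
drifts in some good affine action.
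\item[(F4)] For all marked $c,c'$ some tame function cuts out $\gp{c}\gp{c'}$.
\end{itemize}
In (F3) we can deal with finitely many pairs at once by taking a product of
actions. If we include the action on $\C$ where $g$ translates by $\chi(g)$,
then all drifts are non zero and distinct drifts are linearly independent.

\begin{lem} \label{fi}
The group $\Z$ is flexible. If $G'$ has finite index in a marked fibred group
$G$, then $G'$ is flexible if and only if $G$ is.
\end{lem}
\begin{proof}
For $\Z$ we use a unipotent Jordan block in (F1) and the indicator function of
the complement of $\gp{c}\gp{c'}$ in (F4). All marked elements are
commensurable, which gives (F2) and (F3).

Restriction and induction transfer (F1) and (F2) in both directions, and (F3)
and (F4) restrict to $G'$. A good action of $G'$ on $M$ induces a good action of
$G$ on the affine space of $G'$-equivariant maps $G\rightarrow M$, and
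evaluation at 1 shows that different drifts stay different. For (F4) in $G$,
extend a function for powers of $c,c'$ by the constant 1 and apply (\ref{av}).
\end{proof}

\subsection{Bending}

We will often use the following standard deformation (compare \cite{jm}). Let a
group act on an oriented tree with base vertex $o$, and let $\rho$ be a
homomorphism from it to a group $L$. Suppose each edge has a label $z_\ep\in L$,
with $z_{g\ep}=\rho(g)z_\ep\rho(g)^{-1}$. Let $z(p,q)$ be the ordered product of
the $z_\ep^{\pm 1}$ along the path from $p$ to $q$, with signs given by the
orientation. Then $\rho_z(g)=z(o,go)\rho(g)$ is a homomorphism, and for every
vertex $p$
\[
\rho_z(g)=z(o,p)\,z(p,gp)\rho(g)\,z(o,p)^{-1}.
\]
So moving the base vertex conjugates $\rho_z$, and $\rho_z(g)$ is conjugate to
$\rho(g)$ whenever $g$ is elliptic.

\section{Extending representations across one edge}

We call a splitting of a marked fibred group \emph{elementary} if it has one
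orbit of edges, the $c_\ep$ are marked, the vertex groups are flexible, and
every marked hyperbolic element is a power of an element of translation length
one. \emph{In Sections 3, 4 and 5 we assume that $G$ has an elementary
splitting.} Our aim is to prove that $G$ is flexible. Fix an edge $e$, with
initial vertex $o$ and stabiliser $C=\gp{c}$.

If $G=V_1*_CV_2$ then translation lengths are even, so all marked elements are
elliptic. There is a retraction $r_1:G\rightarrow V_1$ which sends $g\in V_2$ to
$c^{\chi(g)}$, and likewise $r_2$. These take marked elements to marked
elements, so tame representations and good actions of $V_j$ extend to $G$.

Otherwise $G=\gp{V,x\mid xc'x^{-1}=c}$, where $V$ is the stabiliser of $o$, the
edge $e$ ends at $xo$, and we may take $\chi(x)=0$. Let $\xi:G\rightarrow\Z$ be
the exponent sum of $x$, and call $\xi(g)$ the \emph{height} of the edge $ge$.
There are pairwise non conjugate marked elements $s_1,\ldots,s_r\in xV$ such
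that each marked hyperbolic element is conjugate to a power of some $s_i$. The
axis of $s_i$ consists of the edges $s_i^ke$, which have height $k$ and all
point the same way. For $n$ dividing $m$ we put
\[
G[n]=\chi^{-1}(n\Z),\qquad V[n]=V\cap G[n],\qquad
G[n,m]=G[n]\cap\xi^{-1}(m\Z).
\]
Then $G[n]$ is transitive on edges and equals
$\gp{V[n],x\mid xc'^nx^{-1}=c^n}$.

Suppose that $\rho$ maps $V$ to a linear algebraic group $L$, that
$X\rho(c')^nX^{-1}=\rho(c)^n$ for some $X\in L$, and that $Z\leq L$ is a closed
connected subgroup centralising $\rho(c)^n$. Define $\rho'$ on $G[n]$ to agree
with $\rho$ on $V[n]$ and send $x$ to $X$. Given $z_0,\ldots,z_{m-1}\in Z$, with
subscripts read modulo $m$, we bend the restriction of $\rho'$ to $G[n,m]$ using
the labels
\[
z_{ge}=\rho'(g)z_{\xi(g)}\rho'(g)^{-1}\qquad(g\in G[n]).
\]
Call the result $\pi$. It agrees with $\rho$ on $V[n]$. Since $G=G[n]C$, the
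element $\pi(gs^mg^{-1})$ is conjugate to $\rho(s^m)$ for all $s\in V$ and
$g\in G$. So only the marked hyperbolic elements need attention. As
$G=G[n,m]\gp{c}\gp{s_i}$, every conjugate of an $s_i$ is conjugate under
$G[n,m]$ to a member of the finite set
\[
\Sigma=\{c^as_ic^{-a}:0\leq a<n,\ 1\leq i\leq r\},
\]
which does not depend on $m$. For $\sigma\in\Sigma$ and $j\in\Z$ let
$h_j(\sigma)=\sigma^jc^b$, where $0\leq b<n$ is chosen to put this in $G[n]$.
Then
\begin{equation} \label{hol}
\pi(\sigma^m)=\Big(\prod_{j=0}^{m-1}
\rho'(h_j(\sigma))\,z_j\,\rho'(h_j(\sigma))^{-1}\Big)\rho'(\sigma^m).
\end{equation}
In $L^\Sigma$, let $Z_j$ be the conjugate of the diagonal copy of $Z$ by
$(\rho'(h_j(\sigma)))_\sigma$ and let $\gamma=(\rho'(\sigma^n))_\sigma$, so that
$Z_{j+n}=\gamma Z_j\gamma^{-1}$. Let $H$ be generated by the $Z_j$ for $j\in\Z$,
and let $K$ be the identity component of the Zariski closure of $\gp{H,\gamma}$.

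\begin{lem} \label{ctl}
The group $H$ is closed and connected, with $[K,K]\leq H$. For a suitable $m$,
the tuples $(\pi(\sigma^m))_{\sigma\in\Sigma}$ obtained by varying
$z_0,\ldots,z_{m-1}$ form a full coset of $H$ in $K$.
\end{lem}
\begin{proof}
The closures $Y_k$ of $Z_0Z_1\cdots Z_{kn-1}$ are irreducible and increase with
$k$, so they equal some $Y$ for all large $k$. From
$Y_{k+1}\supseteq\gamma Y_k\gamma^{-1}$ we get $\gamma Y\gamma^{-1}=Y$, and then
$Y_{2k}\supseteq Y_k\gamma^kY_k\gamma^{-k}$ gives $YY\subseteq Y$. Thus $Y$ is a
connected algebraic group. It is the product of any two of its dense
constructible subsets, so $Y=Z_0\cdots Z_{2kn-1}=H$ for large $k$. The closure
of $\gp{H,\gamma}$ is commutative modulo $H$. By (\ref{hol}) the tuples form the
set $H\gamma^{m/n}$ when $m$ is large, and we choose $m$ so that
$\gamma^{m/n}\in K$ as well.
\end{proof}

Write $K_\sigma$ for the projection of $K$ to the factor $\sigma$. We call
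$\sigma$ \emph{flat} if it commutes with $c$, in which case every $h_j(\sigma)$
does too. Otherwise $c^\sigma=\sigma^{-1}c\sigma$ is a marked element of $V$
which is not commensurable with $c$. In that case $K_\sigma$ contains $Z$ and
its conjugate by $\rho'(h_{-1}(\sigma))$, an element which conjugates
$\rho(c)^n$ to $\rho(c^\sigma)^n$. Up to conjugacy in $V$ the pairs
$(c,c^\sigma)$ are just the pairs $(c,c^{s_i})$, so they are known before $n$ is
chosen.

\begin{prop} \label{aff}
Two marked elements of a vertex group which are not commensurable have different
drifts in some good affine action of $G$.
\end{prop}
\begin{proof}
Only the HNN case remains. Take a good action $\rho$ of $V$ on a space $M$ in
which all drifts are non zero, and in which the given pair and each pair
$(c,c^{s_i})$ with $s_i$ not flat have independent drifts. On adding trivial
factors and the inverse of the determinant, we can assume that $\dim M\geq 3$
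and that all linear parts lie in $SL(M)$. Choose $n$ so that $c^n$ and $c'^n$
act by translations. Choose $X\in SL(M)$ taking $\delta(c')$ to $\delta(c)$, and
let $Z$ be the stabiliser of $\delta(c)$ in $SL(M)$.

We apply Lemma \ref{ctl} to the linear parts. If $\sigma$ is flat then
$K_\sigma=Z$. If not then $K_\sigma$ contains the stabilisers of two independent
vectors, so it contains all elementary matrices for a suitable basis and equals
$SL(M)$. As $\dim M\geq 3$, neither of these groups has a trivial composition
factor in its adjoint representation. The same follows for $K$, whose Lie
algebra is a submodule of the sum of those of the $K_\sigma$. But $K/H$ is
connected and commutative, so $K=H$. We can therefore make every $\pi(\sigma^m)$
a translation. Then $\pi$ is a good action of $G[n,m]$, which we induce to $G$.
\end{proof}

For the linear version we recall some facts about the algebra $\cA$ of
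endomorphisms commuting with a nilpotent endomorphism $N$ of a space $W$. The
quotient $\cA/\rad\cA$ is a product of matrix algebras, one of degree $d_j$ for
each block size $j$ which occurs $d_j$ times. If $N^{k+1}=0$ and $U$ is an
$\cA$-submodule of $W$ then:
\begin{itemize}
\item[(i)] if $U\neq 0$ then $U\supseteq\im N^k$;
\item[(ii)] if $U$ meets $\ker N\setminus\im N$ then $U\supseteq\ker N$;
\item[(iii)] if $U\not\subseteq\ker N^k$ then $U=W$.
\end{itemize}
Indeed blocks of size $k+1$ are injective modules over $\C[N]/(N^{k+1})$, which
gives (i), while the vectors in (ii) and (iii) generate respectively a trivial
and a free direct summand.

\begin{prop} \label{ext}
In the HNN case, let $\rho_0$ be a tame representation of $V$ in which $c$ and
$c'$ have the same type. Then there are a balanced representation $\kappa$ of
$V$ and a tame representation $\pi$ of some $G[n,m]$ with these properties.
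\begin{itemize}
\item[(a)] On $V[n]$ we have $\pi=\rho$, where
$\rho=\rho_0\oplus\rho_0^*\oplus\kappa$. Each $G$-conjugate of a marked $s\in V$
has the same type in $\pi$ as $s$ has in $\rho$.
\item[(b)] If $\sigma$ is conjugate to some $s_j$, the edge $\ep$ is on its
axis, and the vector $v$ and covector $f$ are fixed by $\pi(c_\ep^n)$, then
$f(\pi(\sigma^{mq})v)=f(v)$ for all $q\in\Z$.
\item[(c)] If $r\geq 1$ then $\pi(s_i^m)=I$ for one index $i$, which may be
chosen in advance.
\end{itemize}
\end{prop}
\begin{proof}
Take a good action of $V$ on $M$ with non zero drifts, such that $\delta(c)$ and
$\delta(c^{s_i})$ are independent whenever $s_i$ is not flat. The associated
linear representation $\widehat M=M\oplus\C u$ is balanced, since each marked
element has one block of size 2 and the rest of size 1. Choose $k\geq 1$ so that
all blocks in the type of $\rho_0(c)$ have size at most $k+1$. Let $\rho$ be the
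representation on
\[
W=W_1\oplus W_1^*,\qquad\mbox{where }
W_1=\rho_0\oplus\mathrm{Sym}^k\widehat M.
\]
Choose $n$ making $\rho(c)^n$ and $\rho(c')^n$ unipotent. They are conjugate on
$W_1$, so we can take $X$ to be the sum of an automorphism of $W_1$ and its
contragredient. Every $\rho'(g)$ then has this form, and so has determinant 1.

Let $\cA$ be the centraliser algebra of $N=\log\rho(c)^n$. Let $Z$ consist of
the elements of $\cA$ with determinant 1 in each simple factor of $\cA/\rad\cA$.
Then $Z$ is connected, with unipotent radical $R_u(Z)=1+\rad\cA$ and semisimple
quotient. It spans $\cA$, because every $d_j$ is even and so none equals 1. Any
$\rho'(g)$ which commutes with $N$ lies in $Z$, since $W_1$ and $W_1^*$ make
inverse contributions to each determinant. Hence $K_\sigma=Z$ if $\sigma$ is
flat.

If $\sigma$ is not flat, we claim that $K_\sigma$ is irreducible. An invariant
subspace $U\neq 0$ is a submodule for the centraliser algebras of both $N$ and
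$N'=\log\rho(c^\sigma)^n$. On $\widehat M$ these two operators kill $M$, and the
vectors $p=Nu$ and $q=N'u$ are independent. The monomial $p^k$ is a multiple of
$N^k(u^k)$, so it lies in $U$ by (i). It is killed by $N'$, but it is not in
$\im N'$ because $N'$ maps $\mathrm{Sym}^k\widehat M$ into the multiples of $q$.
So $U\supseteq\ker N'$ by (ii). Now a functional on $\mathrm{Sym}^k\widehat M$
which vanishes on multiples of $q$ but not on $p^k$ is a vector of $W$ in
$\ker N'\setminus\ker N^k$. Thus $U=W$ by (iii), proving the claim. Being a
connected irreducible subgroup of $SL(W)$, the group $K_\sigma$ is semisimple.

In both cases $H$ projects onto $K_\sigma$, using $[K,K]\leq H$ in the second.
So $K=HK_0$, where $K_0$ is the identity component of the kernel of
$K\rightarrow K_{s_i}$. The image of $K$ in $\prod K_\sigma/R_u(K_\sigma)$ is
connected and maps onto each of these semisimple factors, so it is semisimple.
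The image of $K_0$ is connected and normal in it, hence perfect, and therefore
equals the image of $[K_0,K_0]\leq H\cap K_0$. It follows that each coset of $H$
in $K$ contains an element of $K_0$ whose components all lie in the groups
$R_u(K_\sigma)$.

By Lemma \ref{ctl} we can thus arrange that $\pi(\sigma^m)=I$ when $\sigma=s_i$
or $\sigma$ is not flat, and that $\pi(\sigma^m)\in 1+\rad\cA$ for the remaining
$\sigma\in\Sigma$. Then $\pi$ is tame and satisfies (a) and (c). For (b) we may
conjugate $\sigma$ into $\Sigma$ and assume that it is flat, so that $c_\ep=c$.
The rank one operator $vf$ lies in $\cA$, so $f(hv)=\tr(hvf)=0$ for every
$h\in\rad\cA$.
\end{proof}

\begin{co} \label{fn}
A tame function on a vertex group, which is invariant under given subgroups on
the left and on the right, extends to a tame function on $G$ with the same
invariance.
\end{co}
\begin{proof}
It is enough that each tame representation of the vertex group is a direct
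summand of the restriction of a tame representation of $G$. For an amalgam use
the retraction. For an HNN extension first balance it by (F2), then apply
Proposition \ref{ext} and induce to $G$.
\end{proof}

\section{Jordan types, drifts and double cosets}

The first proof uses homomorphisms which vanish on one chosen class of marked
elements, much as Wise \cite{wtub} uses one homomorphism for each slope in
$\Z^2$. Let $J_k$ be a nilpotent Jordan block of size $k$.

\begin{prop} \label{bal}
The group $G$ satisfies (F2).
\end{prop}
\begin{proof}
Let $\rho$ be tame. For an amalgam choose $\rho_j$ making
$\rho|_{V_j}\oplus\rho_j$ balanced. Then in
$\rho\oplus\rho_1r_1\oplus\rho_2r_2$ every marked element has the type of $c$.

For an HNN extension choose $\rho_0$ making $\rho|_V\oplus\rho_0$ balanced. As
$c$ and $c'$ are conjugate in $G$, they have the same type in $\rho$ and so also
in $\rho_0$. Take $\pi$ from Proposition \ref{ext}, induce it to $G$, and add
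$2[G:G[n,m]]$ copies of $\rho$. All marked elliptic elements now have the same
type, and it remains to correct the $s_i$.

Fix $i$. We claim there is a homomorphism $\lambda$ from a finite index subgroup
$G'$ to $\C$ which vanishes on a power of $s_i$, but not on any marked element
of $G'$ which is elliptic or $G$-conjugate to a power of $s_j$ for $j\neq i$. By
Lemma \ref{sep} there is a normal subgroup $G_1$ of finite index such that
$s_j\in G_1Cs_iC$ only if $s_j\in Cs_iC$. Apply Lemma \ref{cov} to
$s_1,\ldots,s_r$ to get $G'\leq G_1$. For a conjugate $\sigma$ of some $s_j$,
let $\widetilde\sigma$ be its power which traces a circuit; there are finitely
many of these up to conjugacy in $G'$. Put $\lambda=\chi-\eta$, where
$\eta\in H^1(T/G';\C)$ is generic subject to $\lambda(\widetilde{s_i})=0$. On
marked elliptic elements we have $\lambda=\chi\neq 0$.

Let $\sigma$ be conjugate to $s_j$ with $j\neq i$. If $\widetilde\sigma$ and
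$\widetilde{s_i}$ trace different circuits then these are independent in
homology, so $\lambda(\widetilde\sigma)\neq 0$. Suppose they trace the same
circuit, of length $l$. Then the axis of $\sigma$ has consecutive edges $he$ and
$hs_je$ lying in the orbits $G'e$ and $G's_ie$. This gives $s_j\in G_1Cs_iC$, so
$s_j=c^as_ic^b$, and $a+b\neq 0$ because $s_j$ is not conjugate to $s_i$. Hence
$\lambda(\widetilde\sigma)=l(\chi(s_j)-\chi(s_i))\neq 0$, proving the claim.

For $k\geq 2$, let $D_{ik}$ be the number of blocks of size $k$ in the type of
$s_i$, minus the number in the type of $c$. Adding the representation
$g\mapsto\exp(\xi(g)J_k)$ raises $D_{1k},\ldots,D_{rk}$ by 1. Adding the
representation induced from $g\mapsto\exp(\lambda(g)J_k)$ lowers $D_{ik}$ by a
positive integer $n_i$. Neither operation alters any other $D_{jl}$, and both
keep the marked elliptic elements of equal type. So we use the first to make
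every $D_{ik}\geq 0$, take $n_1\cdots n_r$ copies of the result, and use the
second to make every $D_{ik}=0$. The numbers of blocks of size 1 then agree by
dimension.
\end{proof}

\begin{prop} \label{dr}
The group $G$ satisfies (F3).
\end{prop}
\begin{proof}
Let $c_1,c_2$ be marked and not commensurable. As in Lemma \ref{fi}, an action
of a finite index subgroup is enough. A homomorphism $\eta$ to $\C$ gives a good
action by translations, with drifts $\eta(s)/\chi(s)$.

First let $c_1$ be hyperbolic, so that we are in the HNN case. If $c_2$ is
elliptic then $\eta=\xi$ works. It also works if $c_2$ has the same axis as
$c_1$, for powers with equal $\xi$ differ by a non trivial element of an edge
group and so have different $\chi$. Otherwise the axis of $c_1$ has an edge
$\ep$ which is not on the axis of $c_2$. The edges of the latter axis form one
orbit $\gp{s}\ep'$ with $s$ marked. As $\gp{s}G_{\ep'}$ is separable, there is a
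normal subgroup $G'$ of finite index such that $G'\ep$ misses this axis. The
class in $H^1(T/G';\C)$ dual to the edge $G'\ep$ then vanishes on a power of
$c_2$. It does not vanish on a power of $c_1$, whose axis crosses all of its
edges in one direction.

Now let both be elliptic. By Proposition \ref{aff} we can assume that their
fixed sets are disjoint. Let $[p_1,p_2]$ be the shortest path from the first of
these to the second, and let $\ep$ be its last edge. Then $c_2$ and $c_\ep$ fix
$p_2$ and are not commensurable, so they have independent drifts in a good
action of $G$. We are done unless $\delta(c_1)=\delta(c_2)$.

Choose $G'$ of finite index with three properties. Its marked elements act by
translations (Selberg's lemma for the linear parts), no other edge of
$[p_1,p_2]$ is in $G'\ep$ (Lemma \ref{sep}), and its marked hyperbolic elements
are commensurable with elements tracing circuits (Lemma \ref{cov}). Let $z$ be a
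linear involution fixing $\delta(c_\ep)$ and negating $\delta(c_2)$. It commutes
with the action of $G'\cap G_\ep$. So we can bend the action of $G'$, with base
vertex $p_1$, using $z_\ep=z$ and trivial labels outside $G'\ep$. A circuit
crosses $G'\ep$ at most once, so an element tracing it and marked now has linear
part of order at most 2. Thus the new action is good. The drift of $c_1$ is
unchanged and that of $c_2$ has been negated.
\end{proof}

\begin{prop} \label{dc}
If $G$ satisfies (F1) then it satisfies (F4).
\end{prop}
\begin{proof}
Let $\rho$ be faithful and tame, and let $c_1,c_2$ be marked.

\noindent{\bf Case 1}: $c_1,c_2$ are not commensurable.

Add to $\rho$ an embedding in integral unitriangular matrices of the quotient
$\Lambda$ from Lemma \ref{sep}. By Proposition \ref{dr} and (\ref{av}), we can
assume that the $\rho(c_i)$ are unipotent and that there is a good action on $M$
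where $c_1,c_2$ are translations by independent vectors $w_1,w_2$. Write this
action as $w\mapsto L(g)w+t(g)$, and fix a linear map $P:M\rightarrow\C^2$
taking $w_1,w_2$ to the standard basis. Here ``invariant'' will mean under $c_1$
on the left and $c_2$ on the right.

The tame function $a(g)=\det(Pw_1,PL(g)w_2)$ is invariant and $a(1)=1$. Where
$a(g)\neq 0$ we define $y_1(g),y_2(g)\in\C$ by
\[
Pt(g)=y_1(g)Pw_1+y_2(g)PL(g)w_2.
\]
Replacing $g$ by $c_1g$ adds 1 to $y_1$, and replacing it by $gc_2$ adds 1 to
$y_2$. So the matrix
\[
\rho(c_1)^{-y_1(g)}\rho(g)\rho(c_2)^{-y_2(g)}-I
\]
is invariant. Complex powers of a unipotent matrix are polynomial in the
exponent. Hence on multiplying by a high enough power of $a(g)$, its entries
become tame functions on $G$ which vanish where $a$ does, and so are invariant
everywhere.

These entries and $a-1$ all vanish on $\gp{c_1}\gp{c_2}$, and at any common zero
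we have $\rho(g)=\rho(c_1)^{y_1}\rho(c_2)^{y_2}$. Take logarithms in the summand
$\Lambda$. There the logarithms of group elements are rational matrices with
bounded denominators, and those of $c_1,c_2$ commute and are independent. So
$y_1,y_2$ are rational with bounded denominators. As $\rho$ is faithful, the
common zero set is a finite union of double cosets $\gp{c_1}g\gp{c_2}$. By Lemma
\ref{sep}, an invariant function which factors through a finite quotient removes
all of these except $\gp{c_1}\gp{c_2}$.

\noindent{\bf Case 2}: $\gp{c_1}\gp{c_2}=\gp{s}$ is cyclic.

On the subgroup $\gp{s}F$, which has finite index, put
$u(g)=s^{-\chi(g)/\chi(s)}g\in F$. The entries of $\rho(u(g))^{\pm 1}$ are tame
functions, and we have $u(sg)=u(g)$ and $u(gs)=s^{-1}u(g)s$. So for
$h_1,\ldots,h_l$ in the centraliser $C_G(s)$, the functions
\[
\tr\rho\big(h_1u(g)^{\pm 1}h_1^{-1}\cdots h_lu(g)^{\pm 1}h_l^{-1}\big)-\dim\rho
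\]
are tame, invariant under $s$ on both sides, and zero on $\gp{s}$. Extend them
by 1 to $G$. By the Hilbert basis theorem finitely many of them have the same
common zeros as the whole family.

Let $g\notin\gp{s}$ be a common zero, if there is one. The conjugates of $u(g)$
under $C_G(s)$ generate a subgroup of $F$ on which $\rho$ has constant trace. It
is therefore unipotent, hence nilpotent, hence cyclic. No non trivial element is
conjugate to its inverse, so $u(g)$ is central in $C_G(s)$. The free group
$C_G(s)\cap F$ then has a non trivial centre and is cyclic, say $\gp{u_0}$. Thus
all common zeros lie in $\gp{s}\gp{u_0}$. We need one more tame function,
invariant under $s$ on both sides, whose zero set meets this group in $\gp{s}$.

If $u_0$ is elliptic then it fixes a unique vertex, since $F$ meets edge groups
trivially, and $s$ fixes this vertex too. We use (F4) for the vertex group and
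Corollary \ref{fn}. If $u_0$ is hyperbolic then Lemma \ref{cov} gives $G'$, an
integer $p>0$ and a homomorphism $\eta:G'\rightarrow\C$ with $s^p,u_0^p\in G'$
and $\eta(u_0^p)\neq 0$. Then $\lambda=\chi(s^p)\eta-\eta(s^p)\chi$ kills $s^p$
but no element $s^ju_0^l\in G'$ with $l\neq 0$. We extend $|\lambda|^2$ by 1 and
apply (\ref{av}).
\end{proof}

\section{Faithful representations}

By a \emph{pairing} we mean a $G$-invariant function $B$ on ordered pairs of
edges of $T$ such that $g\mapsto B(e,ge)$ is tame. So pairings correspond to
tame functions which are invariant under $C$ on both sides. A pair of edges is
\emph{axial} if the two are equal or lie on the axis of one marked element. A
reduced edge path $\ep_1,\ldots,\ep_l$ is \emph{critical} if $(\ep_1,\ep_{l-1})$
is axial but $(\ep_1,\ep_l)$ is not, and we then call $(\ep_1,\ep_l)$ a critical
pair of length $l$.

\begin{lem} \label{pp}
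If some pairing $B\geq 0$ vanishes on all axial pairs and is positive on all
critical pairs, then $G$ satisfies (F1).
\end{lem}
\begin{proof}
Write $B(\ep,\ep')=f_\ep(v_{\ep'})$ for equivariant families of vectors $v_\ep$
and covectors $f_\ep$ in a tame representation $\rho$. Add two trivial summands
and replace these by $(v_\ep,1,0)$ and $(f_\ep,0,1)$. This leaves $B$ unchanged,
and provides a fixed vector $v_*$ and covector $f_*$ with
$f_*(v_\ep)=f_\ep(v_*)=1$ and $f_*(v_*)=0$. Take $y\in\C$ transcendental over
the countable field generated by the values of $B$, and bend $\rho$ using
\[
z_\ep=I+yv_\ep f_\ep,\qquad z_\ep^{-1}=I-yv_\ep f_\ep.
\]

To see that $\rho_z$ is tame we need only consider $\rho_z(s_i)=z_e\rho(s_i)$.
The span $U$ of the $v_\ep$ over the axis of $s_i$ is invariant under
$\rho(s_i)$. It contains $v_e$ and is killed by $f_e$, so $z_e$ acts trivially
on $U$ and on the quotient by $U$. Hence $\rho_z(s_i)$ has the same eigenvalues
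as $\rho(s_i)$.

Suppose $go\neq o$, and let the path from $o$ to $go$ be $\ep_1,\ldots,\ep_l$
with orientation signs $\tau_1,\ldots,\tau_l$. Then
\[
f_*(\rho_z(g)v_*)=\sum_{k\geq 1}y^k\sum_{j_1<\cdots<j_k}
\tau_{j_1}\cdots\tau_{j_k}\,
B(\ep_{j_1},\ep_{j_2})\cdots B(\ep_{j_{k-1}},\ep_{j_k}).
\]
Cut the path into blocks from left to right, beginning a new block at the first
edge which does not form an axial pair with the first edge of the current block.
Say there are $b$ blocks. Within a block all pairs are axial and all signs
agree. So a non zero term uses at most one edge from each block. Thus the degree
in $y$ is at most $b$, and all non zero terms of degree $b$ have the same sign.
The term using the first edge of every block is non zero, because consecutive
ones form critical pairs. Hence the sum is non zero and $\rho_z(g)\neq I$.

The kernel of $\rho_z$ does not depend on the base vertex, so it fixes every
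vertex and lies in $C$. Adding $g\mapsto\exp(\chi(g)J_2)$ makes the
representation faithful.
\end{proof}

\begin{co} \label{am}
If the elementary splitting is an amalgam then $G$ is flexible.
\end{co}
\begin{proof}
The axial pairs are the equal pairs, and the critical pairs are the translates
of $(e,ge)$ for $g\in V_j\setminus C$. If $\beta_j$ cuts out $C$ in $V_j$ then
$\beta_1r_1+\beta_2r_2$ gives a pairing as in Lemma \ref{pp}. Now apply Section
4.
\end{proof}

We turn to the HNN case, and treat short and long critical pairs separately. For
the purpose of proving (F1) we may assume $r\geq 1$, because marking $xc$ as
well keeps the splitting elementary.

\begin{lem} \label{short}
For every $d$ there is a pairing $B\geq 0$ which vanishes on axial pairs and is
positive on critical pairs of length at most $d$.
\end{lem}
\begin{proof}
Put $l=2d+2$ and delete from $T$ the interiors of the edges whose height is
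$d+1$ modulo $l$. Let $T_0$ be the component containing $e$. Its stabiliser $Y$
lies in $\ker\xi$ and is transitive on the edges of $T_0$ of each height
$-d,\ldots,d$, so $Y$ is an iterated amalgam of $l$ conjugates of $V$. Its marked
elements are elliptic, so $Y$ is flexible by Corollary \ref{am}. Collapsing each
component to a point gives a splitting of $\xi^{-1}(l\Z)$ with one orbit of
edges and vertex group $Y$. It is elementary, since the conjugates of $s_i^l$
have translation length one in it.

For $1\leq i\leq r$ and $|k|\leq d$ let $C_{ik}=s_i^kCs_i^{-k}\leq Y$. Cut out
$CC_{ik}$ in $Y$, extend this function to $\xi^{-1}(l\Z)$ by Corollary \ref{fn},
and then extend by zero to get $\beta$ on $G$. Set
\[
B_{ik}(e,ge)=\beta(gs_i^{-k})-\beta(s_i^{\xi(g)-k}).
\]
This is invariant under $C$ on both sides. The second term is tame because $s_i$
is marked, so $B_{ik}$ is a pairing. It vanishes on $(e,s_i^je)$ for every
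$j\in\Z$. An edge of $T_0$ of height $k$ has the form $\ep=hs_i^ke$ with
$h\in Y$, and then $B_{ik}(e,\ep)=\beta(h)$. If this is zero then
$\ep\in Cs_i^ke$, so $(e,\ep)$ is axial.

Every axial pair is a translate of some $(e,s_i^je)$, and every critical pair of
length at most $d$ is a translate of some $(e,\ep)$ with $\ep$ in $T_0$. So
$B=\prod_i\sum_k|B_{ik}|^2$ is as required.
\end{proof}

\begin{lem} \label{long}
There is a pairing $B\geq 0$ which vanishes on axial pairs and is positive on
all sufficiently long critical pairs.
\end{lem}
\begin{proof}
After translating a critical path $\ep_1,\ldots,\ep_l$, we can assume that
$\ep_1,\ldots,\ep_{l-1}$ lie on the axis of some $s_i$ and that $\ep_l$ leaves
this axis at $o$. Let $\ep_0$ be whichever of $e$ and $s_i^{-1}e$ has the same
height as $\ep_l$. Then $\ep_l=g\ep_0$ for some $g\in V\setminus G_{\ep_0}$, and
we can take $\chi(g)=0$. There are finitely many choices of $(i,\ep_0)$. We deal
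with one of them, and add the resulting pairings at the end.

By (F4) and (F2) for $V$ there is a balanced representation $\rho_0$, with $v$
and $f$ fixed by $G_{\ep_0}$, such that $h\mapsto f(\rho_0(h)v)$ cuts out
$G_{\ep_0}$ in $V$. In particular $f(v)=0$. Take $\pi$ and $G'=G[n,m]$ from
Proposition \ref{ext} with $\pi(s_i^m)=I$, and extend $f$ by zero on the new
summands. Translating $v$ and $f$ by $\pi$ gives $v_\ep$ and $f_\ep$ for each
$\ep$ in the orbit $G'\ep_0$. Put $v_\ep=0$ and $f_\ep=0$ for all other edges.
Let $b(p,q)$ be the sum of the covectors $\pm f_\ep$ along the path from $p$ to
$q$, with the orientation signs. Writing $\iota\ep$ for the initial vertex of
$\ep$, we define
\[
D(\ep,\ep')=b(\iota\ep,\iota\ep')(v_{\ep'}),\qquad
B(\ep,\ep')=\sum_{h\in G'\backslash G}|D(h\ep,h\ep')|^2.
\]
The function $D$ is $G'$-invariant. For a vertex $p$ the map $h\mapsto b(p,hp)$
is a cocycle on $G'$. Its coordinates are therefore matrix coefficients of an
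extension of the trivial representation by $\pi^*$, and this extension is tame.
So $h\mapsto D(\ep,h\ep')$ is tame on $G'$ for all $\ep,\ep'$, and $B$ is a
pairing.

Suppose $\ep,\ep'$ lie on the axis of a conjugate $\sigma$ of some $s_j$, with
$\ep'\in G'\ep_0$. By comparing heights, the edges of $G'\ep_0$ on this axis are
the $\sigma^{-mq}\ep'$. Such an edge contributes
$\pm f_{\ep'}(\pi(\sigma^{mq})v_{\ep'})$ to $D(\ep,\ep')$, and by Proposition
\ref{ext}(b) this is $\pm f(v)=0$. Thus $D$, and hence $B$, vanishes on all
axial pairs.

For our critical path we have
$b(\iota\ep_1,\iota\ep_l)=b(\iota\ep_1,o)+b(o,\iota\ep_l)$. The second covector
is 0 or $\pm f_{\ep_l}$, so it kills $v_{\ep_l}$. The first is a sum over edges
$s_i^{mq}\ep_0$. These are all crossed in the same direction, and all have
covector $f$ since $\pi(s_i^m)=I$. If $l\geq m+2$ there is at least one such
edge. Then $D(\ep_1,\ep_l)$ is a non zero multiple of $f(\rho_0(g)v)\neq 0$.
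\end{proof}

\begin{thm} \label{elem}
A marked fibred group with an elementary splitting is flexible.
\end{thm}
\begin{proof}
Amalgams were covered in Corollary \ref{am}. For an HNN extension, add the
pairing of Lemma \ref{long} to that of Lemma \ref{short} for large $d$. Then
Lemma \ref{pp} gives (F1), and Propositions \ref{bal}, \ref{dr} and \ref{dc}
give the rest.
\end{proof}

\section{Polynomially growing monodromy implies linearity}

We first remove the restriction on translation lengths.

\begin{prop} \label{gen}
If a marked fibred group $G$ has a splitting in which the $c_\ep$ are marked and
the vertex groups are flexible, then $G$ is flexible.
\end{prop}
\begin{proof}
Apply Lemma \ref{cov} to the hyperbolic elements of the marking to obtain $G'$.
For a connected subgraph $\Delta$ of $T/G'$, let $G_\Delta$ be the stabiliser in
$G'$ of a component $T_\Delta$ of its preimage. We show that $G_\Delta$ is
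flexible by induction on the number of edges of $\Delta$. Lemma \ref{fi} deals
with a single vertex, and at the end it takes us from $G'$ back to $G$.

A marked hyperbolic element $g\in G_\Delta$ is commensurable with some $s\in G'$
which traces a circuit. Such an $s$ is not a proper power in $G'$, so $g$ is a
power of $s$. Their common axis lies in $T_\Delta$, so $s\in G_\Delta$. Now pick
an edge of $\Delta$ and collapse all edges of $T_\Delta$ which do not lie over
it. In the resulting splitting of $G_\Delta$ the vertex groups are flexible by
induction. The element $s$ has translation length 0 or 1, because a circuit uses
our edge at most once. So Theorem \ref{elem} applies.
\end{proof}

\begin{thm} \label{main}
Let $\alpha$ be a polynomially growing automorphism of $F_n$. Then
$F_n\rtimes_\alpha\Z$ embeds in $GL(d,\C)$ for some $d$. Moreover, given finitely
many elements outside $F_n$, we can choose $d$ and the embedding so that all of
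their eigenvalues are roots of unity.
\end{thm}
\begin{proof}
Let $G$ be the subgroup from Lemma \ref{hier}. Mark the generators of the edge
groups in all of the splittings used to build $G$. Also mark a positive power in
$G$ of each conjugate of each given element by a coset representative of $G$.
Starting from $\Z$ and applying Proposition \ref{gen} at each stage, we find
that $G$ is flexible. A faithful tame representation of $G$ then induces the
required representation of $F_n\rtimes_\alpha\Z$.
\end{proof}

By \cite{but} the field $\C$ cannot be replaced here by a field of positive
characteristic.

\section{No uniform bound on the dimension}

For $n\geq 3$ let $\Gamma_n=F_n\rtimes_\alpha\gp{t}$, where $F_n$ is free on
$x_1,\ldots,x_n$ and $\alpha(x_j)=x_jx_1^{j-1}$. This is the family proposed at
the end of \cite{but}, and $\Gamma_3$ is Gersten's group. Writing $a=x_1$, we
have
\[
\Gamma_n=\gp{t,a,x_2,\ldots,x_n\mid ta=at,\ x_j^{-1}tx_j=ta^{j-1}}.
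\]
We will see that a faithful representation gives a line of nilpotent matrices on
which the Jordan type degenerates at $n$ points. The next lemma limits how often
this can happen. It uses kernel bundles, as in the study of modules of constant
Jordan type \cite{bp}.

\begin{lem} \label{pen}
Let $N,M$ be complex $d$ by $d$ matrices with $N+yM$ nilpotent for all $y$, and
suppose that $N+yM$ has $b$ Jordan blocks for generic $y$. If $n$ distinct values
of $y$ give one and the same Jordan type, which is not the generic type, then
$n\leq d-b$.
\end{lem}
\begin{proof}
On $\PP^1$ consider $\theta=y_0N+y_1M:\cO^d\rightarrow\cO^d(1)$. The kernel
$K_j$ of $\theta^j$ is a subbundle of $\cO^d$, and we put $Q_j=\cO^d/K_j$. The
fibre of $K_j$ at $y$ lies in $\ker(N+yM)^j$, with equality for generic $y$. Let
$k\geq 1$ be least such that equality fails at our $n$ points.

The map $Q_k\rightarrow Q_{k-1}(1)$ induced by $\theta$ is injective on sheaves,
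but by the choice of $k$ it is not injective on the fibres at these points. So
if $E(1)$ is the saturation of its image and $q$ is the rank of $Q_k$, we have
$\deg E+q\geq\deg Q_k+n$. Also $\deg E\leq\deg Q_{k-1}$, because $Q_{k-1}/E$ is
a quotient of a trivial bundle. Therefore
\[
n\leq q+\deg Q_{k-1}-\deg Q_k=q+\deg(K_k/K_{k-1}).
\]
Let $l_1,\ldots,l_b$ be the generic block sizes. Then
$q=\sum_{l_j\geq k}(l_j-k)$, and the rank of $K_k/K_{k-1}$ is the number of
$l_j\geq k$. Since $\theta^{k-1}$ embeds $K_k/K_{k-1}$ in $\cO^d(k-1)$, its
degree is at most $k-1$ times its rank. Hence
$n\leq\sum_{l_j\geq k}(l_j-1)\leq d-b$.
\end{proof}

\begin{thm} \label{low}
For all $n\geq 3$ we have $n+2\leq m(\Gamma_n)=m_0(\Gamma_n)\leq 2n$.
\end{thm}
\begin{proof}
The presentation above shows that $\Gamma_n$ is tubular with $n$ primitive
slopes, so the upper bound is \cite{wtub} Proposition 3. By \cite{but} Theorem
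6.1, if $T,A$ are commuting invertible matrices over any field with $T,TA,TA^2$
all conjugate, then the eigenvalues of $A$ are roots of unity. So in any
representation the image of $a$ has a unipotent power, which rules out
faithfulness in positive characteristic.

Now regard $\Gamma_n$ as a subgroup of $GL(d,\C)$, and let $N,M$ be the
logarithms of the unipotent parts of $t,a$. These commute, and $N+jM$ is the
logarithm of the unipotent part of $ta^j$. So $N+jM$ is conjugate to $N$ for
$j=0,\ldots,n-1$.

Suppose that $N$ has the generic Jordan type of the line $N+yM$. Then near $y=0$
the line lies in the conjugacy class of $N$, so $M$ is tangent to this class and
$M=NY-YN$ for some $Y$. It follows that $\tr(Mz)=0$ for all $z$ in the
centraliser algebra $\cA$ of $N$. As $M\in\cA$, this gives $M\in\rad\cA$. So
some positive power $a^p=\exp(pM)$ lies in the nilpotent group $1+\rad\cA$. The
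element $h=x_2ax_2^{-1}$ commutes with $t$, hence is a unit of $\cA$, and so
$ha^ph^{-1}$ lies in $1+\rad\cA$ too. This is impossible, as $a^p$ and
$ha^ph^{-1}$ generate a non abelian free group.

Thus Lemma \ref{pen} gives $d\geq n+b$. If $b=1$ then some $N+y'M$ is a single
Jordan block, and $N,M$ are polynomials in it with no constant term. Then $N+yM$
is a single block unless its linear coefficient vanishes, which happens for at
most one $y$. We have $n\geq 3$ exceptional values, so $b\geq 2$.
\end{proof}

Three questions remain after these results.

\noindent{\bf Question 1}: Is $F_n\rtimes_\alpha\Z$ linear whenever $\alpha$ is
exponentially growing? By Theorem \ref{main} such a group is hyperbolic relative
to linear subgroups. It need not split over $\Z$, however, and we do not know
how to extend representations from these subgroups.

\noindent{\bf Question 2}: Are the groups in Theorem \ref{main} linear over
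$\Z$? Our proof uses both transcendentals and the algebraic closure of $\C$.

\noindent{\bf Question 3}: Is $m_0(\Gamma_n)=2n$ for all $n$, as it is for
$n=3$?

\end{document}
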